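# A Kazhdan–Lusztig formula for affine iquantum groups via orthogonal bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf U^\imath\subset\mathbf U$ be a split affine quantum symmetric pair of type ADE. We give a Kazhdan–Lusztig formula for the boundary $q$-character of every simple $\mathbf U^\imath$-module that occurs in a finite-dimensional $\mathbf U$-module. The algebra $\mathbf U^\imath$ acts by Hecke modifications of orthogonal bundles on the minimal resolution of a Kleinian singularity. We prove that the multiplicity spaces in the associated decomposition theorem are simple and pairwise non-isomorphic. Composition multiplicities of restricted standard modules are then dimensions of intersection cohomology stalks on stacks of orthogonal Cohen–Macaulay modules.

## 1. Introduction

### 1.1. Background

Let $\mathbf U$ be the quantum loop algebra of a simple Lie algebra of type ADE. Nakajima [N01] realized its simple finite-dimensional modules through perverse sheaves on graded quiver varieties. This led to a formula for all their $q$-characters [N04].

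The split affine iquantum group $\mathbf U^\imath$, or generalized $q$-Onsager algebra, is a coideal subalgebra of $\mathbf U$. Its Drinfeld presentation is due to Lu and Wang [LW21]; see also [Z22]. The Cartan currents of $\mathbf U^\imath$ and $\mathbf U$ were compared in classical types in [P25, LiP25], and in all types by Lu and Pan [LP26]. This comparison gives the boundary $q$-character of any restricted $\mathbf U$-module; see also [ALPV26]. Restrictions become reducible at special spectral parameters, and the comparison does not determine their simple constituents. In rank one, simple modules were studied by Ito and Terwilliger [IT10].

In type AIII, Su and Wang [SW24] obtained simple modules and a multiplicity formula from Steinberg varieties of type C; see also [LSX26]. For general types, Li [Li19] introduced fixed loci of involutions on quiver varieties and used stable envelopes to construct actions of twisted Yangians. Nakajima [N25] showed that this construction needs a compatible polarization, which he found for orthogonal instantons in types A, D and $\mathrm E_6$. A geometric theory of characters is anticipated in [N25] and [LiP26].

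### 1.2. Goal

Our goal is to prove the Kazhdan–Lusztig formula for split affine iquantum groups of all ADE types.

The main difficulty is simplicity. Nakajima's proof uses highest weight vectors, whereas each current of $\mathbf U^\imath$ mixes raising and lowering operators. We show instead that, after trivial bundles are added, elementary Hecke correspondences generate enough of the convolution algebra to reach its semisimple quotient.

Hecke operators along curves on a surface appear in [GKV95]; see [DPSSV26] for recent developments. Our use of Cohen–Macaulay modules is close in spirit to [KS16].

### 1.3. Main results

Let $X\to\operatorname{Spec}R$ be the minimal resolution of the Kleinian singularity of the given type. Let $\mathcal M_h$ be the stack of graded maximal Cohen–Macaulay $R$-modules of character $h$ with a unimodular symmetric form. It has finitely many points. Taking global sections defines a projective morphism $\pi:\mathcal B_h\to\mathcal M_h$ from a smooth stack of orthogonal bundles on $X$.

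The fiber $\mathfrak L_M$ over $M$ is the fixed locus of an involution on a graded Lagrangian quiver variety. It is a disjoint union of pieces $\mathfrak L_{M,\mu}$ indexed by monomials $\mu$. The decomposition theorem gives
$$\pi_*\mathbb C=\bigoplus_{\lambda\in\Lambda_h}L_\lambda\otimes \mathrm{IC}_\lambda ,\qquad L_\lambda\neq0. \tag{1.1}$$
Here $\lambda=(M,\kappa)$, where $\kappa$ is a character of $\pi_0\operatorname{Aut}(M)$. A subscript $\kappa$ denotes an isotypic part. Define a unitriangular matrix by
$$P_{\lambda\lambda'}=\sum_k\dim\mathcal H^k_M(\mathrm{IC}_{\lambda'})_\kappa,\qquad \lambda=(M,\kappa).$$

**Theorem A** (Theorem 6.2). *Each $L_\lambda$ is a simple $\mathbf U^\imath$-module. Two of them are isomorphic exactly when their labels agree up to free summands. Moreover, $[H^*(\mathfrak L_M)_\kappa:L_{\lambda'}]=P_{\lambda\lambda'}$, and the boundary $q$-character of $L_\lambda$ is*
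$$\operatorname{ch}^\imath L_\lambda=\sum_{\lambda'=(M',\kappa')\in\Lambda_h}(P^{-1})_{\lambda\lambda'}\sum_\mu\dim H^*(\mathfrak L_{M',\mu})_{\kappa'}\ \bar\mu .$$

The fundamental $\mathbf U$-modules $V_i(c)$ correspond to the non-free indecomposable graded Cohen–Macaulay modules $M_{i,c}$.

**Theorem B** (Theorem 6.5). *For $M=\bigoplus_k(M_{i_k,c_k}\oplus M_{i_k,c_k}^\vee)\in\mathcal M_h$, we have*
$$\Big[\bigotimes_kV_{i_k}(c_k)\Big]=\sum_{\lambda\in\Lambda_h}\dim\mathcal H^*_M(\mathrm{IC}_\lambda)\,[L_\lambda]$$
*in the Grothendieck group of $\mathbf U^\imath$. Every $\mathbf U^\imath$-composition factor of a finite-dimensional $\mathbf U$-module of type 1 is therefore some $L_\lambda$.*

### 1.4. Organization

Section 2 contains the algebraic preliminaries. Section 3 treats orthogonal bundles and their modifications. The generation theorem is proved in Section 4, and the action of $\mathbf U^\imath$ is constructed in Section 5. Theorems A and B are proved in Section 6.

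### 1.5. Perspectives

The set $\Lambda_h$ is defined geometrically. We describe it completely only in type $\mathrm A_{2r}$ (Corollary 6.6). We do not treat modules with general boundary parameters, nor non-split pairs. For quasi-split pairs, it is natural to twist the duality by an automorphism of $X$.

## 2. Affine iquantum groups

In this section, we recall the Drinfeld presentation and verify its relations for some explicit operators. Throughout, $v\in\mathbb C$ is transcendental.

### 2.1. Drinfeld presentation

Let $(c_{ij})_{i,j\in I}$ be a Cartan matrix of type ADE, and write $i\sim j$ if $c_{ij}=-1$. The subalgebra $\mathbf U^\imath\subset\mathbf U$ is generated by $F_i+\varsigma_iE_iK_i^{-1}$, for $i\in I\cup\{0\}$. All choices of nonzero $\varsigma_i$ are related by rescaling the Chevalley generators. We choose them so that $\mathbb K_i=-1$ for $i\in I$ and $\mathcal C=1$, in the notation of [LP26].

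By [LW21, Z22], in the form stated in [LP26, §2.5], $\mathbf U^\imath$ is generated by the coefficients of $B_i(z)=\sum_{k\in\mathbb Z}B_{i,k}z^k$ and $\Theta_i(z)\in1+z\mathbf U^\imath[[z]]$, with defining relations
$$[\Theta_i(z),\Theta_j(w)]=0,\qquad g_{ij}(zw)\Theta_i(z)B_j(w)=g_{ij}(z/w)B_j(w)\Theta_i(z),\tag{2.1}$$
$$\begin{aligned}&(v^{c_{ij}}z-w)B_i(z)B_j(w)+(v^{c_{ij}}w-z)B_j(w)B_i(z)\\&\qquad=\frac{\delta_{ij}\,\delta(zw)}{1-v^2}\big((v^2z-w)\Theta_i(w)+(v^2w-z)\Theta_i(z)\big),\end{aligned}\tag{2.2}$$
$$[B_{i,k},B_{j,l}]=0\qquad(c_{ij}=0),\tag{2.3}$$
$$B_{i,k}^2B_{j,l}-[2]B_{i,k}B_{j,l}B_{i,k}+B_{j,l}B_{i,k}^2=B_{j,l}\qquad(i\sim j).\tag{2.4}$$
Here $g_{ij}(z)=\frac{1-v^{-c_{ij}}z}{1-v^{c_{ij}}z}$ and $\delta(z)=\sum_{k\in\mathbb Z}z^k$.

### 2.2. Boundary $q$-characters

Put
$$\vartheta(z)=\frac{1-z^2}{1-v^{-2}z^2},\qquad\beta(x,u)=\frac{v-v^{-1}xu}{x-u}.$$
Then $\beta(v^2/x,u)=\beta(x,u)^{-1}$, $\beta(\pm v,u)=\pm1$, and
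$$\log\big(\beta(x,z)\beta(x,z^{-1})\big)=\sum_{n\ge1}\frac{1-v^{2n}}n\big(x^{-n}-(v^2/x)^{-n}\big)z^n.\tag{2.5}$$

Let $\mathcal Y$ be the abelian group generated by symbols $Y_{i,c}$, for $i\in I$ and $c\in\mathbb C^\times$, subject to $Y_{i,c}Y_{i,1/c}=1$. We call its elements *types*. Set
$$A_{i,a}=Y_{i,a/v}Y_{i,av}\prod_{j\sim i}Y_{j,a}^{-1}.$$
Let $\bar\mu$ denote the class of $\mu$ modulo the elements $Y_{i,\pm1}$ of order two.

We let $Y_{i,c}$ contribute the factor $\beta(vc,z)\beta(vc,z^{-1})$ to the eigenvalue of $\Theta_i(z)/\vartheta(z)$. By (2.5), this identifies the classes $\bar\mu$ with distinct joint eigenvalues, called $\ell$-weights. The character $\operatorname{ch}^\imath$ records the dimensions of the generalized eigenspaces.

We shall use the following consequence of [LP26, Theorem B]. On a finite-dimensional $\mathbf U$-module of type 1, $\Theta_i(z)$ is triangular for the weight grading, with diagonal part $\vartheta(z)\psi_i^+(z)\psi_i^-(z^{-1})$. We normalize $V_i(c)$ so that $K_i\psi_i^+(z)$ acts on its highest weight vector by $\frac{v-cz}{1-vcz}$. Then $\operatorname{ch}^\imath$ of a restriction is its usual $q$-character, read in the variables $\bar Y_{i,c}$.

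### 2.3. Operators on configurations

A *configuration* $\mathbf x$ assigns to each $i\in I$ a finite multiset $\mathbf x_i$ of entries $x=ae^\xi$. Here $a\in\mathbb C^\times$ is the *weight* of $x$, and $\xi$ is a linear form in auxiliary variables. The configuration is *generic* if the $\xi$ are independent variables. Its type is the product of the $Y_{i,a/v}$ over all entries.

To *move* $x\in\mathbf x_i$ is to replace it by $x^{-1}$ and to add an entry $vx$ to $\mathbf x_j$ for each $j\sim i$. Denote the result by $\mathbf x^x$. We consider functions $f$ of configurations which are unchanged when a pair $x,v^2/x$ is deleted from some $\mathbf x_i$.

Choose $o:I\to\{0,1\}$ with $o(i)\ne o(j)$ for $i\sim j$. Let $\varepsilon_i$ be the character of $\mathcal Y$ with $\varepsilon_i(Y_{j,c})=(-1)^{\delta_{ij}}$. Put $\phi_i(u)=\prod_{x\in\mathbf x_i}\beta(x,u)$, and define
$$\Theta_i(z)=\vartheta(z)\phi_i(z)\phi_i(z^{-1}),\qquad (B_{i,k}f)(\mathbf x)=\varepsilon_i^{o(i)}\sum_{x\in\mathbf x_i}x^k\prod_{x'\in\mathbf x_i\setminus x}\beta(x',x)\,f(\mathbf x^x).\tag{2.6}$$
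These formulas resemble the GKLO-type operators of [LWW26].

**Lemma 2.1.** *Expand any of (2.1)–(2.4) by means of (2.6), starting from a generic configuration. Then each final configuration has the same coefficient on both sides.*

*Proof.* Moving $x\in\mathbf x_i$ multiplies $\phi_i(u)$ and $\phi_j(u)$, for $j\sim i$, respectively by
$$\alpha(x,u)=\frac{(x-u)(vx-v^{-1}u)}{(v-v^{-1}xu)(1-xu)},\qquad\gamma(x,u)=\frac{v-xu}{vx-u}.$$
We have $\alpha(x,z)\alpha(x,z^{-1})=g_{ii}(z/x)/g_{ii}(zx)$, and likewise for $\gamma$ and $g_{ij}$. This gives (2.1). Relation (2.3) is clear.

Consider (2.2) with $i\sim j$. Moving $x$ in $B_i(z)$ imposes $z=x^{-1}$. The path $(x,vx)$ is killed by $v^{-1}z-w$. Paths moving two original entries cancel, because $(y-vx)\gamma(x,y)$ is symmetric and the two orders carry opposite signs $\varepsilon$.

For $i=j$, paths moving two original entries cancel because $(v^2y-x)\alpha(x,y)$ is antisymmetric. Let $\rho_x$ be the coefficient of the returning path $(x,x^{-1})$. Partial fractions give
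$$\Psi(u):=\phi_i(u)\phi_i(u^{-1})=1-(1-v^{-2})\sum_{x\in\mathbf x_i}\frac{\rho_x\,(v^2x^{-1}-x)\,u}{(u-x)(u-x^{-1})}.\tag{2.7}$$
The right side of (2.2) is $\frac{v^2\delta(zw)}{1-v^2}$ times the difference of the expansions of $(z^{-1}-z)\Psi(z)$ at $0$ and $\infty$. By (2.7), both sides of (2.2) equal
$$\delta(zw)\sum_x\rho_x(v^2x^{-1}-x)\big(\delta(zx)+\delta(z/x)\big).$$

In (2.4), the signs $\varepsilon$ turn $-[2]$ into $[2]$. Moving $x_1$ and then $x_2$ at $i$, with $y$ moved at $j$ in any of the three positions, gives a symmetric factor times $\alpha(x_1,x_2)K(x_1,x_2,y)$, where
$$\begin{aligned}K&=\gamma(x_1,y)\gamma(x_2,y)+[2]\gamma(x_1,y)\gamma(y,x_2)+\gamma(y,x_1)\gamma(y,x_2)\\&=\gamma(x_1,y)\gamma(x_2,y)\frac{(v-v^{-1})\,y\,(v^2x_2-x_1)}{(vy-x_1)(vy-x_2)}.\end{aligned}$$
Thus $\alpha K$ is antisymmetric in $x_1,x_2$, and these paths cancel. The residues of this identity at $y=vx_1$ and at $x_1=vy$ give the cancellation for the triples $\{x_1,x_2,vx_1\}$ and $\{y,vy,x_2\}$.

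A path has coefficient zero if it moves one member of a pair $x,v^2/x$. The remaining paths have the net effect of moving one original entry $y\in\mathbf x_j$. Relative to the right side of (2.4), their total coefficient is $\sum_x\rho_xK(x,x^{-1},y)+\Psi(vy)$. This equals $1$ by (2.7). ∎

## 3. Orthogonal bundles

In this section, we construct $\pi$ and study pairs of bundles in one fiber.

### 3.1. The McKay correspondence

Fix a finitely generated subgroup $\Xi\subset\mathbb C^\times$ containing $-1$ and $v^{1/2}$. All weights, including those in $\mathcal Y$, are now taken in $\Xi$, which may be enlarged at will. Fix a homomorphism $\nu:\Xi\to\mathbb R$ with $\nu(v)=1$.

Let $\mathbb G$ be the diagonalizable group with character group $\Xi$. It acts on $\mathbb C^2$ by scalars, so that the coordinates have weight $v^{-1}$. Let $\Gamma\subset SL_2$ be the finite group of type $I$, let $R=\mathbb C[\mathbb C^2]^\Gamma$, and let $C=\bigcup_iC_i\subset X$ be the exceptional divisor.

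All sheaves and modules are $\mathbb G$-equivariant. Cohomology, Ext groups and Euler characteristics $\chi$ are $\Xi$-graded, and a superscript $\mathbb G$ denotes invariants. Coherent sheaves on $X$ have no $H^2$, and $K_X=\mathcal O\otimes v^{-2}$.

Write $T^*=\mathcal Ext^1(T,\mathcal O)$. Give $S_i=\mathcal O_{C_i}(-1)$ the equivariant structure with weights in $v^{\mathbb Z/2}$ for which $S_i^*\cong S_i$. This self-duality and Serre duality give
$$\chi(S_i,S_j)=\delta_{ij}(1+v^2)-\delta_{i\sim j}\,v.\tag{3.1}$$

We use the following form of the McKay correspondence [GSV83, KV00, VdB04].

- There are globally generated bundles $\mathcal R_j$, for $j\in I\cup\{0\}$, with $\mathcal R_0=\mathcal O$ and $R\Gamma(\mathcal R_j\otimes S_i)=\delta_{ij}\mathbb C$.
- The bundle $\mathcal P=\bigoplus_j\mathcal R_j^\vee$ is tilting. Its endomorphism algebra is the affine preprojective algebra $\widetilde\Pi$, of global dimension two.
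- The functor $N=\operatorname{Hom}(\mathcal P,-)$ identifies iterated extensions of the $S_i\otimes a$ with finite-dimensional graded modules over $\Pi=\widetilde\Pi/(e_0)$. We do not distinguish between them.
- The functor $H^0$ is an equivalence from sums of twists of the $\mathcal R_j^\vee$ to graded maximal Cohen–Macaulay (MCM) modules. Write $P_M$ for the bundle corresponding to $M$.
- Each MCM module has the form $M(W)=(W\otimes\mathbb C[\mathbb C^2])^\Gamma$, for a representation $W$ of $\Gamma\times\mathbb G$.

Call a bundle $P$ *admissible* if $H^1(P)=H^1(P^\vee)=0$. By Grothendieck duality, this holds exactly when $H^1(P)=0$ and $H^0(P)$ is MCM. In that case $H^0(P^\vee)=H^0(P)^\vee$.

**Lemma 3.1.** *(1) The functor $N$ identifies admissible bundles $P$ having $H^0(P)=M$ with submodules $N'\subset N(P_M)$ such that $e_0N'=M$.*

*(2) A family of admissible bundles over a stack of finite type has a resolution $0\to P\to Q^0\to Q^1\to0$. Each $Q^k$ is filtered by bundles $\mathcal R_j\otimes V$, with $V$ a graded vector bundle on the base.*

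*Proof.* Since $\mathcal P^\vee$ is globally generated, $\operatorname{Ext}^1(\mathcal P,P)=0$. So $N(P)$ determines $P$, and it embeds in $\operatorname{Hom}_R(H^0\mathcal P,M)=N(P_M)$. Conversely, $N(P_M)/N'$ is a $\Pi$-module $T$. The map $P_M\to T$ is onto, because $T$ is generated by $\mathcal P$. Its kernel is locally free, since $T$ is pure of dimension one, and admissible, since $R\Gamma(T)=0$.

For (2), the modules $N(P^\vee)$ form a flat family, and have projective dimension at most one by (1). Cover this family by $\bigoplus_j\widetilde\Pi e_j\otimes V_j$. The kernel is a flat family of projectives, which we filter by the degrees of its generators. Then dualize. ∎

Let $\mathfrak G_M$ be the projective variety of the submodules in (1). Define
$$\mathcal C_i(P)=R\operatorname{Hom}(S_i,P)[1]=R\Gamma(C_i,P\otimes S_i),$$
with weight components $\mathcal C_s$, for $s=(i,a)$. In families, this is a complex of vector bundles in degrees $0,1$. Up to a twist it is $H^0(P|_{C_i})\to P_p$, for a fixed point $p\in C_i$. Serre duality gives
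$$\mathcal C_i(P^\vee)\cong v^2\,\mathcal C_i(P)^\vee[-1].\tag{3.2}$$
In particular $H^0\mathcal C_i(P_M)=0$, and hence
$$H^0\mathcal C_i(P)=\operatorname{Hom}(S_i,P_M/P)\qquad(P\in\mathfrak G_M).\tag{3.3}$$

Put $M_{i,c}=H^0(\mathcal R_i\otimes vc)$. For $M=\bigoplus_kM_{i_k,c_k}$, the variety $\mathfrak G_M$ parametrizes submodules of the largest quotient of $N(P_M)$ which is a $\Pi$-module. This quotient is projective, hence injective. The smallest member of $\mathfrak G_M$ is $\bigoplus_k\mathcal R_{i_k}\otimes vc_k$, so by (3.3) the socle of the quotient is $\bigoplus_kS_{i_k}\otimes vc_k$.

Thus $\mathfrak G_M$ is a graded Lagrangian quiver variety [Lus98, ST11]. By [N01, §§7, 13, 14],
$$H^{\rm odd}(\mathfrak G_M)=0,\qquad\dim H^*(\mathfrak G_{M_{i,c}})=\dim V_i(c).\tag{3.4}$$

### 3.2. Moduli stacks

*Orthogonal* means equipped with a unimodular symmetric form. Write $\mathsf H(P)=P\oplus P^\vee$ for the hyperbolic object. Let $\mathcal M_h$ be the stack of orthogonal MCM modules of character $h$. Let $\mathcal B_h$ be the stack of orthogonal admissible bundles $E$ with $H^0(E)\in\mathcal M_h$, and put $\mathcal B=\bigsqcup_h\mathcal B_h$.

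**Proposition 3.2.** *The stack $\mathcal M_h$ is a quotient of an affine scheme of finite type by a linear algebraic group, with finitely many orbits. The morphism $\pi:\mathcal B_h\to\mathcal M_h$ is projective.*

*Proof.* Choose a homogeneous Noether normalization $R'\subset R$. The modules in $\mathcal M_h$ are free over $R'$, with generators prescribed by $h$. The graded $R$-module structures and unimodular forms on this free module form an affine scheme. Its orbits correspond to orthogonal representations $W$, and finitely many of these give the character $h$.

Over this scheme, $J=\operatorname{Hom}_{R'}(H^0\mathcal P,M)$ is a flat family of finitely generated $\widetilde\Pi$-modules. By Lemma 3.1, families of admissible bundles over $M$ are the submodules $N'\subset J$ with flat quotient and $e_0N'=\operatorname{Hom}_R(R,M)$. These form a closed subscheme of finitely many graded Quot schemes, which are projective [HS04]. The form on $M$ defines an involution $P\mapsto P^\vee$ of this scheme, and its fixed locus gives $\mathcal B_h$. ∎

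The group $\operatorname{Aut}(M(W))$ is an extension of $O(W)^{\Gamma\times\mathbb G}$ by a unipotent group. Its component group is therefore an elementary abelian $2$-group.

### 3.3. Modifications

Let $Z_h=\mathcal B_h\times_{\mathcal M_h}\mathcal B_h$. We omit $h$ when no confusion can arise. For $(E,E')\in Z$, the bundle $F=E\cap E'$ is admissible and $E+E'=F^\vee$. Put $T=(E+E')/E$. Then
$$F^\vee/F=T^*\oplus T,\qquad E/F=T^*,\qquad E'/F=T.$$
Orthogonal bundles between $F$ and $F^\vee$ in the same fiber of $\pi$ correspond to Lagrangian submodules of $T^*\oplus T$.

Let $Z_d$ be the locally closed substack on which $J/(N(E)+N(E'))$ is flat and $T$ has graded dimension vector $d$. The union $Z_{\le k}$ of the $Z_d$ with $|d|\le k$ is closed. Let $\mathcal N_d$ be the stack of graded $\Pi$-modules of dimension vector $d$, and let $\tau:Z_d\to\mathcal N_d$ send $(E,E')$ to $T$.

The map $\tau$ is onto. Indeed, write $T^*=P/P'$ with $N(P)$ projective, and take the pair $(\mathsf H(P),\mathsf H(P'))$.

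**Lemma 3.3.** *The map $\tau$ is smooth, with relative tangent class $-\chi(\Lambda^2F)^{\mathbb G}$. In particular, $\mathcal B$ and the stacks $Z_s$, for $s=(i,a)$, are smooth.*

*Proof.* Give $E\oplus E'$ the difference of the two forms. Then $F$ is a Lagrangian subbundle. The orbits of $O_n\times O_n$ on Lagrangians in $\mathbb C^n\oplus\mathbb C^n$ are indexed by the dimension $k$ of the intersection with either summand.

A map $P\to P^+$ of $k$-dimensional spaces defines such a triple, namely
$$E=\mathsf H(P)\oplus E_0,\qquad E'=\mathsf H(P^+)\oplus E_0,\qquad F=P\oplus(P^+)^\vee\oplus E_0.$$
The zero map gives a point of the $k$-th orbit, and the normal space there is $\operatorname{Hom}(P,P^+)$. So this family is a transversal slice. Consequently, every family in $Z_d$ has this form smooth-locally on $[X/\mathbb G]$, with $T=P^+/P$. Such a description extends to any infinitesimal lift of the family.

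Fix a lift of $T$ over a small extension of Artinian bases. Locally, the presentation $P\to P^+$ lifts to a presentation of it, uniquely up to isomorphism. Hence the compatible lifts of $(E,E')$ form a gerbe. It is banded by the skew maps $F^\vee\to F$, that is, by $\Lambda^2F$. Since $H^2(\Lambda^2F)=0$, a global lift exists. The lifts form a torsor under the stack of $\Lambda^2F$-torsors, which gives the tangent class. ∎

The next lemma lets us transfer a modification from one direct summand to another.

**Lemma 3.4.** *Let $(E_1,E_1')$ and $(E_2,E_2')$ be families in $Z_d$ with the same $T$. Then*
$$(E_1\oplus E_2,\ E_1'\oplus E_2)\quad\text{and}\quad(E_1\oplus E_2,\ E_1\oplus E_2')$$
*are $\mathbb A^1$-homotopic over $\mathcal N_d$.*

*Proof.* For $F=F_1\oplus F_2$, we have $F^\vee/F=(T^*\otimes\mathbb C^2)\oplus(T\otimes\mathbb C^2)$. Use the Lagrangians $(T^*\otimes l_t^\perp)\oplus(T\otimes l_t)$, where $l_t=\mathbb C(1-t,t)$. ∎

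On $Z_s$, write $T=S_i\otimes a\otimes\ell$ and $\xi=c_1(\ell)$. Let $p_1,p_2:Z_s\to\mathcal B$ be the projections. In terms of Chern roots, put
$$Q_s(\zeta)=\prod_{\eta\in\mathcal C_s^1}(\eta-\zeta)\Big/\prod_{\eta\in\mathcal C_s^0}(\eta-\zeta),$$
expanded in $\zeta^{-1}$.

**Lemma 3.5.** *The map $p_1$ identifies $Z_s$ with the scheme of lines in $H^0\mathcal C_s(E)$. Its relative tangent class is $\ell^{-1}\mathcal C_s-1+\delta_{a^2,v^2}\ell^{-2}$. Moreover:*

1. *If $a\ne\pm v$, then $p_{1*}\xi^m=-[\zeta^{-m-1}]Q_s$ for $m\ge0$.*
2. *If $a=\pm v$, then $p_{1*}\xi^m=\frac12[\zeta^{-m}]Q_s$ for $m\geq 1$, and $p_{1*}1\in\{0,1\}$ is the parity of $\dim H^0\mathcal C_s(E)$.*

*Proof.* A line in $H^0\mathcal C_s(E)$ gives a nonzero map $E\to T^*$. This map is onto, because all summands of $E|_{C_i}$ have degree at least $-1$. Let $F$ be its kernel. Since $\operatorname{Ext}^1(S_i,S_i)=0$, the quotient $F^\vee/F$ is $S_i$ tensored with an orthogonal plane. Of the two isotropic lines, one gives $E$ and the other gives $E'$. This construction works in families.

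The tangent class follows from Lemma 3.3, using
$$[\Lambda^2F]=[\Lambda^2E]-[E\otimes T^*]+[\mathcal O_{C_i}(C_i)](a\ell)^{-2},\qquad\chi(\mathcal O_{C_i}(C_i))=-v^2.$$

Now $Z_s\subset\mathbb P(\mathcal C_s^0)$ is the smooth zero scheme of a section of $\ell^{-1}\mathcal C^1_s$. It has the expected dimension if $a\ne\pm v$, and otherwise it has excess bundle $\ell^{-2}$. The projective bundle formula gives everything except $p_{1*}1$ in case (2).

At a point where $\dim H^0\mathcal C_s=k$, the excess intersection formula on the fiber $\mathbb P^{k-1}$ gives
$$p_{1*}1=[t^{k-1}]\frac{(1+t)^k}{1+2t}=\frac{1-(-1)^k}2.\qquad ∎$$

### 3.4. Types

Define the type of $E$ by
$$\mu(E)=\prod_{i,a}Y_{i,a/v}^{\dim H^0\mathcal C_{i,a}(E)}.$$
It is locally constant by (3.2) and Lemma 3.5(2), which is an equivariant form of Mumford's parity theorem [Mu71]. It is multiplicative in direct sums, and $\mu(\mathsf H(P))=\prod Y_{i,a/v}^{\operatorname{rk}\mathcal C_{i,a}(P)}$.

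Comparing with a hyperbolic pair by Lemma 3.4 and using (3.1), we obtain
$$\mu(E')=\mu(E)\prod_sA_s^{-d_s}\qquad\text{on }Z_d.\tag{3.5}$$
Call an orthogonal bundle *trivial* if it is $\mathcal O\otimes U$ for an orthogonal $\mathbb G$-module $U$.

**Lemma 3.6.** *(1) For each $E\in\mathcal B$ there is $E^\perp\in\mathcal B$ such that $E\oplus E^\perp$ lies in the component of a trivial bundle.*

*(2) Two bundles of the same type lie in one component after suitable trivial bundles are added to them.*

*Proof.* (1) An extension deforms to a direct sum. Each $\mathcal R_j$ is a quotient of a trivial vector bundle with admissible kernel. By Lemma 3.1(2), every admissible bundle therefore has a complement up to deformation. Apply $\mathsf H$ and use $E\oplus E\cong\mathsf H(E)$.

(2) By (1), the quotient $\mathsf G$ of the monoid $\pi_0(\mathcal B)$ by trivial bundles is a group. The Grothendieck group of admissible bundles modulo trivial ones is free on the $\mathcal R_i\otimes a$, with coordinates $\operatorname{rk}\mathcal C_{i,a}$. By (3.2), the dual of $[\mathcal R_i\otimes a]$ is $-[\mathcal R_i\otimes v^2/a]$. Hence $\mathsf H$ induces a homomorphism $\mathcal Y\to\mathsf G$ which is a section of $\mu$. It remains to show that it is onto.

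Let $E$ lie over $M=M(W)$. By Lemma 3.4, two points in one fiber of $\pi$ have the same class modulo the image of $\mathsf H$. Since $\pi$ is proper, it suffices to find $M_1$ such that $M\oplus\mathsf H(M_1)$ degenerates to the sum of a hyperbolic module and a free module.

Decompose $E$ according to the cosets of $v^{\mathbb Z}$ in $\Xi$. Only the cosets $\pm v^{\mathbb Z}$ can give a non-hyperbolic summand of $M$. Twisting by $-1$ if necessary, we may assume that all weights of $W$ lie in $v^{\mathbb Z}$.

Let $w_i$ be the multiplicity in $W$ of the irreducible representation $\rho_i$ of $\Gamma$. Then $M$ is hyperbolic up to a free summand if $w_i$ is even for all real $\rho_i$ with $i\ne0$. Let $d$ be the ungraded dimension vector of $P_M/E$. Comparing ranks of $\mathcal C_i$ gives
$$w_i=2d_i-\sum_{j\sim i}d_j.$$
Both $w$ and $d$ are invariant under duality of representations. The neighbors of a real $\rho_i$ are quaternionic or come in dual pairs, since $\mathbb C^2\otimes\rho_i$ is symplectic. Therefore $M\oplus M_1$ is hyperbolic up to a free summand, where
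$$M_1=\bigoplus_{\rho_j\text{ quaternionic}}M(\mathbb C^2\otimes\rho_j)^{\oplus d_j}.$$

The Koszul sequence $0\to M(\rho_jv^{-1})\to M(\mathbb C^2\otimes\rho_j)\to M(\rho_jv)\to0$ exhibits a Lagrangian submodule. So $M_1$ degenerates to a hyperbolic module. Finally, $M\oplus\mathsf H(M_1)\cong(M\oplus M_1)\oplus M_1$. ∎

## 4. Generators of the convolution algebra

In this section, we prove the generation theorem which replaces highest weight theory.

### 4.1. Convolution and stabilization

Let $\mathcal A_h=H^{BM}_*(Z_h)=\operatorname{Ext}^*(\pi_*\mathbb C,\pi_*\mathbb C)$, with complex coefficients and graded by Ext degree. Let $\widehat{\mathcal A}_h$ be its completion for this grading.

We use the standard results of [CG97, §8.6] in their equivariant form. The algebra $\mathcal A_h$ acts on $H^*(\mathcal B_h)$ and on $H^*(\mathfrak L_M)$, and it surjects onto $\bigoplus_{\lambda\in\Lambda_h}\operatorname{End}L_\lambda$. As $\mathcal A_h$-modules,
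$$[H^*(\mathfrak L_M)_\kappa]=\sum_{\lambda\in\Lambda_h}\dim\mathcal H^*_M(\mathrm{IC}_\lambda)_\kappa\,[L_\lambda].\tag{4.1}$$
The central classes $H^{>0}(\mathcal M_h)$ act by zero on each $L_\lambda$.

We single out the idempotent $1_\mu$ of the locus of type $\mu$, the diagonal classes $p_{s,m}=m!\operatorname{ch}_m(\mathcal C_s)$, and the classes
$$b_s[g]=g(\xi)\cap[Z_s].$$
A class on $\mathcal B_h$ is *tautological* if it lies in the algebra generated by the $1_\mu$, the $p_{s,m}$ and $H^*(\mathcal M_h)$.

Adding $R\otimes U$, for an orthogonal $\mathbb G$-module $U$, defines a map $\sigma_U:\mathcal M_h\to\mathcal M_{h+U}$. It is injective on points. It is smooth, because an orthogonal free summand lifts to every deformation. Its base change along $\pi$ is $E\mapsto E\oplus(\mathcal O\otimes U)$.

Pullback therefore gives a graded homomorphism $\sigma_U^*:\mathcal A_{h+U}\to\mathcal A_h$ preserving $1_\mu$, $p_{s,m}$ and $b_s[g]$. Isometries of a free summand act trivially on $\mathfrak L_M$. Hence $\sigma_U^*$ identifies the summands of (1.1) which meet the open image of $\sigma_U$ with those for $h$, preserving their multiplicity spaces.

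Call a class in $H^{BM}_k$ *pure* if it has the lowest weight $-k$. By strictness of morphisms of mixed Hodge structures, the localization sequence is right exact on pure classes. In particular, pure classes extend from open substacks.

The map from $\mathcal A_h$ to $\bigoplus\operatorname{End}L_\lambda$ is its action on perverse cohomology. It is a morphism of mixed Hodge structures [Sa90]. In degree $k$, its source has weights at least $k$ and its target has weight $k$. Thus the pure classes already surject onto $\bigoplus\operatorname{End}L_\lambda$. The same holds over any open substack of $\mathcal M_h$.

### 4.2. Symbols

A *word* of length $k$ is a product $b_{s_1}[g_1]\cdots b_{s_k}[g_k]$. It is a pure class on $Z_{\le k}$. Put $d=\sum_m s_m$.

Let $\mathrm{Fl}_{\mathbf s}\to\mathcal N_d$ be the stack of flags $0=T_0\subset\dots\subset T_k=T$ whose $m$-th quotient has dimension vector $s_m$. The preprojective relations cut it out in the smooth stack of flagged representations of the doubled quiver. This gives it a virtual class. The *symbol* of the word is the pushforward of $\prod_mg_m(\xi_m)\cap[\mathrm{Fl}_{\mathbf s}]^{\rm vir}$ to $\mathcal N_d$. It is a product in the graded preprojective cohomological Hall algebra.

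**Lemma 4.1.** *On $Z_{\le k}\setminus Z_{\le k-1}$, a word of length $k$ equals the pullback of its symbol along $\tau$.*

*Proof.* The word is the pushforward of a refined intersection class on the stack of chains $(E_0,\dots,E_k)$. Consider the open set where $(E_0,E_k)$ has length $k$. There $\sum_mE_m=E_0+E_k$ by Nakayama's lemma, and the $T_m=(E_0+E_m)/E_0$ form a flag in $T$. The flag recovers $E_m$ as the Lagrangian $T_m^\perp\oplus T_m$. So this open set is $Z_d\times_{\mathcal N_d}\mathrm{Fl}_{\mathbf s}$.

A virtual class depends only on the underlying scheme and the K-theory class of the virtual tangent complex [Si04]. We apply this to finite-dimensional approximations of our quotient stacks. It then suffices to compare two tangent classes.

Put $t_m=[T_m/T_{m-1}]$ and $F_m=E_{m-1}\cap E_m$. Using derived duals, we have
$$[E_m]=[E_{m-1}]+t_m+t_m^\vee,\qquad[F_m]=[E_{m-1}]+t_m^\vee,\qquad[F]=[E_0]+\sum_mt_m^\vee.$$
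It follows that
$$\sum_{m=1}^k[\Lambda^2F_m]-\sum_{m=1}^{k-1}[\Lambda^2E_m]=[\Lambda^2F]+\sum_{m<n}t_mt_n^\vee.$$
By Lemma 3.3, the stack of chains has virtual tangent class
$$-\chi(\Lambda^2F)^{\mathbb G}-k-\sum_{m<n}\chi(t_n,t_m)^{\mathbb G}.$$
By (3.1), this is the sum of the tangent classes of $\tau$ and $\mathrm{Fl}_{\mathbf s}$. ∎

The next argument is the usual induction on socles, as in [N01, SV20].

**Lemma 4.2.** *The symbols of words span the pure classes on $\mathcal N_d$.*

*Proof.* We use induction on $|d|$. Put $\epsilon_i(T)=\dim\operatorname{Hom}(S_i,T)$. For $d\ne0$, the closed sets $\{\epsilon_i\ge1\}$ cover $\mathcal N_d$. It therefore suffices to treat pure classes on $\{\epsilon_i\ge k\}$, by descending induction on $k\ge1$.

If $\epsilon_i(T)=k$, there is a canonical sequence $0\to S_i\otimes V\to T\to T'\to0$ with $\dim V=k$ and $\epsilon_i(T')=0$. By Serre duality, $\operatorname{Ext}^2(T',S_i)=0$. So the stratum where $V$ has graded dimension $e$ is a vector bundle stack over an open part of $\mathcal N_e\times\mathcal N_{d-e}$. Its pure classes are therefore pulled back from pure classes on this product.

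On $\mathcal N_{d-e}$ these are spanned by symbols, by induction. The stack $\mathcal N_e$ classifies graded vector spaces. Order the weights so that $a$ never precedes $v^2a$. Then $\mathrm{Fl}_{\mathbf s}\to\mathcal N_e$ is a flag bundle with its ordinary fundamental class, so symbols span $H^{BM}_*(\mathcal N_e)$.

The concatenation of two such words has symbol supported on $\{\epsilon_i\ge k\}$. By base change, its restriction to $\{\epsilon_i=k\}$ is the pullback of the product of the two symbols. Subtracting these classes completes the induction. ∎

### 4.3. Stable classes

**Lemma 4.3.** *Given $h$ and a degree bound, there is $U$ such that $\sigma_U^*H^*(\mathcal B_{h+U})$ consists of tautological classes up to that degree.*

*Proof.* By Lemma 3.6(2), a first stabilization merges all components of the same type. It is thus enough to work on one component $Y$.

We use group completion. Direct sum makes $H_*(\mathcal B)$ a graded-commutative ring. Let $\mathbb H$ be its localization at $\pi_0(\mathcal B)$. A family $E$ over $Y$ induces a map on homology, which we regard as an element of $\prod_kH^k(Y)\otimes\mathbb H_k$. Divide this element by its constant term, and let $\Upsilon(E)$ be its logarithm. Then $\Upsilon$ is homotopy invariant and additive in direct sums.

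For the universal family, Lemma 3.1(2) gives
$$2\Upsilon(E)=\Upsilon(\mathsf H(E))=\Upsilon(\mathsf H(Q^0))-\Upsilon(\mathsf H(Q^1)).$$
By the splitting principle, the additive characteristic class $V\mapsto\Upsilon(\mathsf H(\mathcal R_j\otimes a\otimes V))$ is a linear combination of the $\operatorname{ch}_m(V)$.

Write $[E]=\sum_j[\mathcal R_j][V_j]$. Then $[V_i]=[\mathcal C_i(E)]$ for $i\in I$. The class $[V_0]$ is determined by these and by $H^0(E)$, since the character of $R$ is invertible in $\mathbb Z[[v^{-1}]]$. Hence $\Upsilon(E)$ has tautological coefficients.

It follows that a homology class of $Y$ orthogonal to all tautological classes vanishes in $\mathbb H$. By Lemma 3.6(1), it is killed by some $\sigma_U$. One $U$ suffices in bounded degree, and the lemma follows by duality. ∎

**Lemma 4.4.** *Given $h$, $d$ and a degree bound, there is $U$ such that, up to that degree,*
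$$\sigma_U^*H_*^{BM}(Z_{h+U,d})\subset p_1^*H^*(\mathcal B_h)\cap\tau^*H^{BM}_*(\mathcal N_d),$$
*where the right side denotes the span of cap products. After enlarging $U$, the classes on $\mathcal B_h$ may be taken tautological.*

*Proof.* For a stack smooth over $\mathcal N_d$, Borel–Moore homology is, up to a shift, cohomology with coefficients in the pullback of the dualizing complex of $\mathcal N_d$. It is therefore contravariant and homotopy invariant for maps over $\mathcal N_d$.

Let $Q\to\mathcal N_d$ parametrize surjections from $\mathbb C^n$ onto each nonzero homogeneous component of $N(T^*)$. This stack is open in a vector bundle, and the codimension of its complement grows with $n$. For large $n$, base change to $Q$ does not alter the groups in question in the given degrees.

Over $Q$ we have $T^*=P/P'$ with $P$ constant. Choose $E^\perp$ such that $\mathsf H(P)\oplus E^\perp$ deforms to $\mathcal O\otimes U$. By Lemma 3.4, on $Z_{h,d}\times_{\mathcal N_d}Q$ the map $\sigma_U$ is homotopic over $\mathcal N_d$ to
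$$(E,E',P')\longmapsto\big(E\oplus\mathsf H(P)\oplus E^\perp,\ E\oplus\mathsf H(P')\oplus E^\perp\big).$$
This map factors through $\mathcal B_h\times Q$. The Künneth formula gives the first assertion. For the second, apply the first to the stabilization supplied by Lemma 4.3. ∎

### 4.4. The generation theorem

**Theorem 4.5.** *The images of $1_\mu$, $p_{s,m}$ and $b_s[g]$ generate $\bigoplus_{\lambda\in\Lambda_h}\operatorname{End}L_\lambda$.*

*Proof.* We first prove a claim by induction on $k$. Given $h$ and a degree bound, there is $U$ with the following property. Up to that degree, every pure class on $Z_{h+U,\le k}$ pulls back to a combination of words of length at most $k$ with tautological coefficients.

For $k=0$ this is Lemma 4.3. Let $U_1$ work for $k-1$. Choose $U_2$ by Lemma 4.4, for $h+U_1$ and the finitely many relevant $d$ with $|d|=k$. Let $\alpha$ be the pullback to $Z_{h+U_1,\le k}$ of a pure class for $h+U_1+U_2$.

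On each of these $Z_d$, the class $\alpha$ is a tautological combination of classes from $\mathcal N_d$. By strictness, the latter can be taken pure. By Lemmas 4.1 and 4.2, we can subtract words so that $\alpha$ vanishes on all these strata. The difference comes from a pure class on $Z_{h+U_1,\le k-1}$. Applying $\sigma_{U_1}^*$ proves the claim.

Now choose $k$ with $Z_h=Z_{h,\le k}$, and take $U$ as in the claim for the finitely many degrees of $\bigoplus\operatorname{End}L_\lambda$. Let $Z^\circ\subset Z_{h+U}$ be the part lying over the image of $\sigma_U$. It is open in $Z_{h+U,\le k}$.

By §4.1, every homogeneous element of $\bigoplus\operatorname{End}L_\lambda$ is induced by a pure class on $Z^\circ$. Extend this class to $Z_{h+U,\le k}$ and apply the claim. Since $H^{>0}(\mathcal M_h)$ acts by zero, the theorem follows. ∎

## 5. The action of $\mathbf U^\imath$

In this section, we lift the operators (2.6) to $\widehat{\mathcal A}_h$.

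### 5.1. Universal formulas

Let $\mathsf S$ be the ring of formal power series in the $p_{i,a,m}$, for $m\ge1$, subject to $p_{i,v^2/a,m}=-(-1)^mp_{i,a,m}$. A *universal function* is a map $f:\mathcal Y\to\mathsf S$. By (3.2), it defines a class in the completed cohomology of each $\mathcal B_h$.

It also has a value on each configuration, obtained by treating $\sum_{x\in\mathbf x_i}(x-v^2/x)$ as the graded Chern character of $\mathcal C_i$. We may add arbitrarily many pairs of weights $a,v^2/a$ without changing the type. Hence $f$ is determined by its values on generic configurations.

**Lemma 5.1.** *For $s=(i,a)$, the operator $b_s[g]$ takes universal functions to universal functions. If the entries $x_k=a_ke^{\xi_k}$ of $\mathbf x_i$ are distinct, then*
$$(b_s[g]f)(\mathbf x)=\sum_{k:\,a_k=a}g(\xi_k)\,\frac{\prod_{l\ne k,\ a_l=v^2/a}(-\xi_l-\xi_k)}{\prod_{l\ne k,\ a_l=a}(\xi_l-\xi_k)}\,f(\mathbf x^{x_k}).\tag{5.1}$$

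*Proof.* On $Z_s$ we have
$$[\mathcal C_j(E')]=[\mathcal C_j(E)]-\big(a\ell-(a\ell)^{-1}\big)\chi(S_j,S_i).$$
Together with (3.5), this shows that $p_2^*f$ is obtained from $p_1^*f$ by the substitution describing a move. So we may assume $f=1$. The formula then follows by summing residues in Lemma 3.5. For $a=\pm v$ and $g=1$, we use
$$\sum_{k=1}^n\prod_{l\ne k}\frac{\xi_k+\xi_l}{\xi_k-\xi_l}=\frac{1-(-1)^n}2.\qquad ∎$$

We pass from (5.1) to (2.6) by inserting a unit, in the spirit of [GTL13]. For $x=be^\eta$, the expression
$$\beta(x,ae^\xi)\,(\eta-\xi)^{\delta_{a,b}}(-\eta-\xi)^{-\delta_{ab,v^2}}$$
is an invertible power series, and it is inverted by $x\mapsto v^2/x$. Take its product over $x\in\mathbf x_i$, and divide by its value at $x=ae^\xi$. For each type this defines an invertible series $u_s\in\mathsf S[[\xi]]$.

Multiplication by $u_s$ turns the fraction in (5.1) into $\prod_{l\ne k}\beta(x_l,x_k)$. The series $u_s$ involves only the node $i$. Multiplying the type by $Y_{i,\pm1}$ multiplies $u_s$ by $\pm1$.

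### 5.2. The relations

**Proposition 5.2.** *There is a homomorphism $\mathbf U^\imath\to\widehat{\mathcal A}_h$, compatible with stabilization, given by*
$$B_{i,k}\mapsto\varepsilon_i^{o(i)}\sum_ab_{i,a}[a^ke^{k\xi}u_{i,a}],$$
$$\Theta_i(z)\mapsto\vartheta(z)\exp\Big(\sum_{n\ge1}\frac{1-v^{2n}}nz^n\sum_{a}\sum_{m\ge0}a^{-n}\frac{(-n)^m}{m!}p_{i,a,m}\Big).$$
*Here $p_{s,0}=\operatorname{rk}\mathcal C_s$, and the coefficients of $u_s$ are pulled back by $p_1$.*

*Proof.* On universal functions these elements act by (2.6). Relation (2.1) is an identity of universal classes on the $Z_s$, so it follows from Lemma 2.1.

Let $\Sigma$ be the difference of the two sides of a coefficient of (2.2), (2.3) or (2.4). By Lemma 2.1, $\Sigma$ kills all universal functions. We prove that $\Sigma=0$ in three steps.

*Step 1: the longest words.* Here $d$ has length two, or has length two at $i$ and one at $j$. Write $\mathcal N_d=[Y_d/G_d]$, with $Y_d$ inside the space of graded representations of the doubled quiver.

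Either $Y_d$ is this whole space, or $d=(i,vb)+(j,b)+(i,b/v)$ and $Y_d=\{xy=0\}\subset\mathbb C^2$. In the second case, the complementary stack is $B\mathbb G_m$ and has no odd cohomology. In both cases, pushforward therefore embeds $H_*^{BM}(\mathcal N_d)$ in $H^*(BG_d)$.

By torus localization, this pushforward sends a symbol to a shuffle product. For an entry $ae^\xi$ preceding $a'e^{\xi'}$, the shuffle kernel is
$$(\xi-\xi')^{\delta_{a',v^2a}}(\xi'-\xi)^{-\delta_{a,a'}}\quad\text{at one node},\qquad(\xi'-\xi)^{\delta_{a,va'}}\quad\text{at adjacent nodes}.$$
In (5.1), moving the first entry multiplies the coefficient of the second by
$$\frac{(\xi-\xi')^{\delta_{a,a'}+\delta_{a',v^2a}}}{(-\xi-\xi')^{\delta_{aa',v^2}+\delta_{aa',1}}}\qquad\text{or}\qquad\frac{(-\xi-\xi')^{\delta_{aa',v}}}{(\xi-\xi')^{\delta_{a',va}}},$$
respectively. Each differs from the shuffle kernel by a factor symmetric in the two entries.

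Thus, up to a nonzero factor, the total symbol of the longest words in $\Sigma$ is the coefficient for moving distinct original entries of a generic configuration. This vanishes by Lemma 2.1. By Lemma 4.1, $\Sigma$ comes from strata of smaller length.

*Step 2: the quadratic relations.* For $i\ne j$ there are no smaller strata in the support. For $i=j$, consider a chain $(E_0,E_1,E_2)$ with $E_0\ne E_2$. Lemma 3.5 gives $E_0+E_1\ne E_2+E_1$, and dually $E_0\cap E_1\ne E_2\cap E_1$. Hence $(E_0,E_2)$ has length two. So $\Sigma$ is a class on the diagonal, and it equals $\Sigma\cdot1=0$.

*Step 3: the Serre relation.* On the support of $\Sigma$, the length at $j$ is one. The length at $i$ is even, as we see by applying $\varepsilon_j$ to (3.5). Hence $\Sigma$ comes from the $Z_s$ with $s=(j,b)$.

The types $A_{j,b}$ are distinct. Fix $\mu$ and $s$, and let $\Sigma'$ be a homogeneous component of $1_\mu\Sigma1_{\mu A_s^{-1}}$. It is compatible with stabilization. By Lemma 4.4, for every $h'$ we can therefore write
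$$\Sigma'=\sum_{r<n}c_r\,b_s[\xi^r]\quad\text{in }\mathcal A_{h'},\qquad c_r\in H^*(\mathcal B_{h'}).$$
The degree of $1_\mu b_s[\xi^r]$ depends only on $\mu,s,r$, so $n$ can be chosen independently of $h'$.

Commuting with $p_{i,vb,1}$ inserts a nonzero multiple of $\xi$. Since $\Sigma'$ kills universal functions, we obtain
$$\sum_rc_r\,p_{1*}\xi^{r+m}=0\qquad(m\ge0).\tag{5.2}$$

Choose $E^\perp$ such that $\mathsf H(\mathcal R_j\otimes b\otimes\mathbb C^n)\oplus E^\perp$ deforms to $\mathcal O\otimes U$, and take $h'=h+U$. Pull (5.2) back along
$$\mathcal B_h\times B\mathbb G_m^n\to\mathcal B_{h'},\qquad(E,V)\mapsto E\oplus\mathsf H(\mathcal R_j\otimes b\otimes V)\oplus E^\perp.$$
Let $t_1,\dots,t_n$ be the Chern roots of $V$. Work over $\mathbb C(t_1,\dots,t_n)$ and modulo $H^{>D}(\mathcal B_h)$, for arbitrary $D$.

Then $Q_s(\zeta)$ is rational. Its nonzero poles are the $t_k$, which are simple and have invertible residues. By Lemma 3.5, $p_{1*}\xi^m=\sum_ke_kt_k^m$ for large $m$, with each $e_k$ invertible. Now (5.2) gives $\sum_{r<n}c_rt_k^r=0$ for all $k$. The Vandermonde determinant shows that the pullback of each $c_r$ is zero.

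Setting $t=0$ gives $\sigma_U^*c_r=0$. Thus $\Sigma'=0$ in $\mathcal A_h$. ∎

## 6. Simple modules and character formulas

The spaces $H^*(\mathfrak L_M)$ and $L_\lambda$ are finite-dimensional and graded, so Proposition 5.2 makes them $\mathbf U^\imath$-modules. In this section, we prove Theorems A and B.

### 6.1. Simplicity

The Cartan currents detect only $\bar\mu$. We first show that the whole algebra detects $\mu$.

**Lemma 6.1.** *Let $L$ be a finite direct sum of modules $L_\lambda$, possibly for different $h$. The image of $\mathbf U^\imath$ in $\operatorname{End}L$ contains all $1_\mu$, $p_{s,m}$ and $b_s[g]$.*

*Proof.* Fix $i$, and let $O\subset\operatorname{End}L$ be generated by the coefficients of $\Theta_i(z)$ and $B_i(z)$. Let $\varepsilon^\pm$ be the character of $\mathcal Y$ which is $-1$ on the $Y_{i,c}$ with $c\in\pm v^{2\mathbb Z}$, and $1$ on the other generators. By (3.5), both $\varepsilon^+$ and $\varepsilon^-$ commute with $O$.

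The sequences $n\mapsto a^nn^m$ are linearly independent. Applying this to $\log\Theta_i(z)$ shows that $O$ contains all $p_{i,a,m}$ with $m\ge0$. Applying it to the $B_{i,k}$, and inverting $u_s$, shows that $O$ contains all $\varepsilon\, b_{i,a}[g]$. Here $\varepsilon=\varepsilon^-$ if $o(i)=0$, and $\varepsilon=\varepsilon^+$ otherwise.

The ranks $p_{i,a,0}$ and the two signs determine the part $\mu_i$ of the type at the node $i$. So it remains to prove that $\varepsilon^\pm\in O$.

Put $O^+=O[\varepsilon^+,\varepsilon^-]$. Its simple modules are simple over $O$. It suffices to show that two $O^+$-composition factors of $L$ which are isomorphic over $O$ have the same signs. The eigenspaces of $\varepsilon^\pm$ will then have comaximal annihilators in $O$.

We first reduce to type $\mathrm A_1$. Consider the map on $\mathfrak L_M$ which remembers the subspaces $e_jN(E)$ for $j\ne i$. For a given image point, there are a largest and a smallest admissible bundle having these subspaces. They are dual to each other, and their quotient is $S_i\otimes\mathsf N$ for a graded orthogonal space $\mathsf N$. The fiber is the variety $OG(\mathsf N)^{\mathbb G}$ of graded Lagrangians $\mathsf L\subset\mathsf N$.

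On this fiber, $H^0\mathcal C_i=\mathsf N/\mathsf L$ by (3.3). By (3.2), Lemma 3.5 and the excess intersection formula, the action of the $p_{i,a,m}$ and $b_{i,a}[g]$ on its cohomology depends only on $\mathsf N$. It is therefore the action on a fiber of $\pi$ in type $\mathrm A_1$.

The homogeneous ideal annihilating the cohomology of all these fibers acts nilpotently on $H^*(\mathfrak L_M)$, by the Leray spectral sequence. By Theorem 4.5 and (4.1), every $O^+$-composition factor $K$ of $L$ is thus a module $L_\lambda$ of type $\mathrm A_1$.

If $\mathsf N$ has weights $x_1^{\pm1},\dots,x_n^{\pm1}$, then the character of $H^*(OG(\mathsf N)^{\mathbb G})$, counted by $\mu_i$, is
$$\prod_kG_{x_k},\qquad G_x=Y_{i,x/v}+Y_{i,1/(vx)}.$$
The component group of $O(\mathsf N)^{\mathbb G}$ permutes the components of this variety freely. So each isotypic part has a rational multiple of this character. Inverting (4.1), we find that the character of $K$ is a nonzero polynomial in the $G_x$.

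Give $Y_{i,c}$ the degree $\nu(c)$. The lowest part of $G_x=G_{1/x}$ is $Y_{i,1/(vx)}$ if $\nu(x)>0$, and is $G_x$ itself if $\nu(x)=0$. For distinct pairs $\{x,1/x\}$, these parts involve disjoint sets of variables $Y_{i,c}$, all with $\nu(c)<0$. They are therefore algebraically independent.

Hence the lowest types of $K$ lie in the free abelian group on the $Y_{i,c}$ with $\nu(c)<0$. The map $\mu\mapsto\bar\mu$ is injective on this group. So the eigenvalues of $\Theta_i(z)$ on $K$ determine its lowest types, and hence both signs. ∎

**Theorem 6.2.** *The map $\mathbf U^\imath\to\bigoplus_{\lambda\in\Lambda_h}\operatorname{End}L_\lambda$ is surjective, and all assertions of Theorem A hold.*

*Proof.* Surjectivity follows from Theorem 4.5 and Lemma 6.1. Thus, for fixed $h$, the $L_\lambda$ are simple and pairwise non-isomorphic. By §4.1, they are unchanged by stabilization.

Suppose that $L_\lambda\cong L_{\lambda'}$, with $\lambda\in\Lambda_h$ and $\lambda'\in\Lambda_{h'}$. By Lemma 6.1, these modules have a type in common. Lemma 3.6(2) then gives $h+U=h'+U'$ for some $U,U'$. So the labels agree after stabilization.

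The multiplicity formula is now (4.1), and the character formula follows by inverting it. ∎

### 6.2. Restrictions of $\mathbf U$-modules

**Lemma 6.3.** *Let $M=\mathsf H(M')$ be hyperbolic. Then $H^{\rm odd}(\mathfrak L_M)=0$, and $(M,\kappa)\in\Lambda_h$ for some $\kappa$.*

*Proof.* Replacing summands by their duals, we may assume that $M'=M(W')$ with $\nu\ge0$ on all weights of $W'$.

For $E\in\mathfrak L_M$, the intersection $N(E)\cap N(P_{M'})$ defines a point $P\in\mathfrak G_{M'}$ and an exact sequence $0\to P\to E\to P^\vee\to0$. Given $P$, the possible $E$ are the orthogonal extensions of this form equipped with a splitting over $X\setminus C$. They are parametrized by $H^1_C(\Lambda^2P)^{\mathbb G}$.

All weights of
$$H^1(X\setminus C,\Lambda^2P)=\big(\Lambda^2W'\otimes H^1(\mathbb C^2\setminus0,\mathcal O)\big)^\Gamma$$
satisfy $\nu\ge2$. Thus $H^2_C(\Lambda^2P)^{\mathbb G}=0$. Since also $H^0_C=0$, the spaces $H^1_C(\Lambda^2P)^{\mathbb G}$ form a vector bundle on $\mathfrak G_{M'}$. Stratifying $\mathfrak L_M$ by the dimension vector of $P_{M'}/P$ and using (3.4), we obtain the first assertion.

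Now take $P=P_{M'}$. Both $H^1(P\otimes P^\vee)$ and $H^1(P^\vee\otimes P^\vee)$ vanish. For $T=P_{M'^\vee}/P^\vee$, we have
$$H^1(P\otimes P)\cong\operatorname{Ext}^2(T,P)\cong v^2\operatorname{Hom}(P,T)^*.$$
The space $\operatorname{Hom}(P,T)$ is a quotient of $\operatorname{Hom}_R(M',M'^\vee)$, whose weights satisfy $\nu\le0$. Hence $H^1(\Lambda^2\mathsf H(P))^{\mathbb G}=0$, and $\mathsf H(P)$ is an open point of $\mathcal B_h$. Its component maps onto the closure of $M$. Some summand of (1.1) therefore has this support. ∎

For generic spectral parameters, a highest weight argument is available.

**Lemma 6.4.** *Let $\mathbb K\supset\mathbb C$ be an algebraically closed field, and let $\Omega\subset\mathbb K^\times$ satisfy $v\Omega=\Omega$ and $\Omega\cap\Omega^{-1}=\emptyset$. Let $m$ be a monomial in the $Y_{i,c}$ with $c\in\Omega$.*

*Suppose that two finite-dimensional $\mathbf U^\imath$-modules over $\mathbb K$ each contain $\bar m$ with multiplicity one. Suppose also that all their $\ell$-weights have the form $\bar m\prod\bar A_{i,a}^{-1}$ with $a\in\Omega$. Then their composition factors containing $\bar m$ are isomorphic.*

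*Proof.* Work on the direct sum of the two modules. Write $\log\Theta_j(z)=\sum_nH_{j,n}z^n$. By (2.1),
$$[H_{j,n},B_{i,k}]=\frac{v^{nc_{ij}}-v^{-nc_{ij}}}n(B_{i,k+n}-B_{i,k-n}).$$
So the sequence $B_{i,k}$ satisfies a linear recurrence, and we can write $B_{i,k}=\sum_{a,r}a^kk^rB_{i,a,r}$. The operator $B_{i,a,r}$ multiplies $\ell$-weights by $\bar A_{i,a}$. It therefore vanishes unless $a$ lies in $\Omega$, $\{\pm1\}$ or $\Omega^{-1}$.

Let $U^+$, $U^0$ and $U^-$ be generated by these three families, with the $H_{j,n}$ included in $U^0$. Separate (2.2) according to the exponents $(a,b)$. When $a$ and $b$ lie in different families, the factors $v^{c_{ij}}z-w$ and $v^{c_{ij}}w-z$ act invertibly. We can then reorder the two operators, up to Cartan terms. Hence the image of $\mathbf U^\imath$ is $U^-U^0U^+$.

On either line of $\ell$-weight $\bar m$, the generators of $U^+$ vanish. The middle part of $B_i(z)$ acts there by $c_+\delta(z)+c_-\delta(-z)$, for scalars $c_\pm$, because it commutes there with $H_{i,1}$. The eigenvalue of $\Theta_i(z)$ has no pole at $\pm1$, so the $(\pm1,\pm1)$ components of (2.2) give $c_\pm^2=0$.

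Thus $U^0$ acts on both lines by the same character. The sum of two nonzero vectors, one from each line, generates a module containing $\bar m$ once. Its unique simple quotient is isomorphic to both composition factors. ∎

**Theorem 6.5.** *Let $M=\bigoplus_{k=1}^r\mathsf H(M_{i_k,c_k})$ and $V=\bigotimes_{k=1}^rV_{i_k}(c_k)$. Then $H^*(\mathfrak L_M)$ and $V$ have the same $\mathbf U^\imath$-composition factors, with multiplicities. Consequently, Theorem B holds.*

*Proof.* Suppose first that $v,c_1,\dots,c_r$ are multiplicatively independent. Then $\mathfrak L_M=\prod_k\mathfrak G_{M_{i_k,c_k}}$, so $\dim H^*(\mathfrak L_M)=\dim V$ by (3.4).

The group $\operatorname{Aut}(M)$ is connected. The space $\operatorname{Ext}_R^1(M,M)$ embeds in $H^1(X\setminus C,\mathcal End\,M)$, which has no invariants by the weight computation in Lemma 6.3. So $M$ is an open point of $\mathcal M_h$, and $H^*(\mathfrak L_M)$ is simple by Theorem 6.2.

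Lemma 6.4 applies with $m=\prod_kY_{i_k,c_k}$. Its hypotheses hold for $H^*(\mathfrak L_M)$ by (3.5), and for $V$ by §2.2 and [FM01, Theorem 4.1]. Hence $V\cong H^*(\mathfrak L_M)$, and $V$ is simple over $\mathbf U^\imath$.

Now let the $c_k$ be arbitrary. Let $\mathbb T=\mathbb G_m^r\subset\operatorname{Aut}(M)$ be the torus scaling the summands $M_{i_k,c_k}$. By Lemma 6.3, the completed equivariant cohomology $\widehat H$ of $\mathfrak L_M$ is free over $\mathbb C[[t_1,\dots,t_r]]$. It is a $\mathbf U^\imath$-module, and its specialization at $t=0$ is $H^*(\mathfrak L_M)$. Similarly, $\widehat V=\bigotimes_kV_{i_k}(c_ke^{t_k})$ specializes to $V$.

Extend scalars to an algebraic closure $\mathbb K$ of the fraction field. Absolute simplicity is a Zariski open condition on the $c_k$, so $\widehat V_{\mathbb K}$ is simple by the first case.

We have $\mathfrak L_M^{\mathbb T}=\prod_k\mathfrak G_{M_{i_k,c_k}}$. By localization, $\widehat H_{\mathbb K}$ has the same dimension as $\widehat V_{\mathbb K}$. Both modules satisfy the hypotheses of Lemma 6.4, with $\Omega=\bigcup_k\mathbb C^\times e^{t_k}$ and $m=\prod_kY_{i_k,c_ke^{t_k}}$. They are therefore isomorphic.

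Every element of $\mathbf U^\imath$ thus has the same trace on $\widehat H$ and $\widehat V$. Setting $t=0$ shows that $H^*(\mathfrak L_M)$ and $V$ have the same composition factors. The formula in Theorem B follows from (4.1). Finally, every simple finite-dimensional $\mathbf U$-module of type 1 is a subquotient of a tensor product of fundamental modules [CP94, §12.2]. ∎

**Corollary 6.6.** *In type $\mathrm A_{2r}$, the simple $\mathbf U^\imath$-modules occurring in finite-dimensional $\mathbf U$-modules of type 1 are in bijection with orthogonal $\mathbb C^\times$-graded MCM modules without free summands, via $M\mapsto L_{(M,1)}$.*

*Proof.* Here $\Gamma$ has odd order, so no nontrivial irreducible representation is self-dual. Every such $M$ is therefore hyperbolic and has connected automorphism group. Apply Lemma 6.3 and Theorems 6.2 and 6.5. ∎
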